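\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ques}[thm]{Question}

\DeclareMathOperator{\spt}{spt}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ve}{\varepsilon}

\title[Universal sets of dimension zero]{Universal sets of dimension zero for Marstrand's projection theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{28A78, 28A80}

\begin{document}

\begin{abstract}
We show that Marstrand's projection theorem holds along a fixed compact set of directions of box dimension zero. For all $1\le m<n$, we construct such a set $D\subseteq G(n,m)$ and a probability measure $\sigma$ on $D$ so that, for every Borel set $E\subseteq\R^n$ and $\sigma$-almost every $V$,
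\[
\dim_H(P_VE)=\min\{\dim_H(E),m\},
\]
and $P_VE$ has positive measure if $\dim_H(E)>m$. The lower bound in the slicing theorem holds as well. The set $D$ is covered by $\exp((\log\log\frac1\delta)^{3+o(1)})$ balls of radius $\delta$, and the exponent $3$ cannot be lowered below $1$. We also obtain a set of pins of the same size which is universal for pinned distances and radial projections in $\R^n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G(n,m)$ be the set of $m$-dimensional subspaces of $\R^n$, and write $P_V$ for the orthogonal projection onto $V\in G(n,m)$. Marstrand \cite{Mar54} in the plane, and Mattila \cite{Mat75} in general, proved that every Borel set $E\subseteq\R^n$ satisfies
\begin{equation}\label{eq:marstrand}
\dim_H(P_VE)=\min\{\dim_H(E),m\}
\end{equation}
for almost every $V$. They also showed that $\cH^m(P_VE)>0$ for almost every $V$ when $\dim_H(E)>m$.

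How many directions does this theorem need? Following Fiedler and Stull \cite{FieStuPinned,FieStuProj}, call $D\subseteq G(n,m)$ \textit{universal} for a class of sets if each $E$ in the class satisfies \eqref{eq:marstrand} for some $V\in D$. The basic question about this notion is the following.

\begin{ques}\label{q:main}
How small can a universal set for the class of all Borel sets be? Can it have dimension zero? Can such a set also give projections of positive measure whenever $\dim_H(E)>m$?
\end{ques}

Exceptional set estimates give what can be deduced from the dimension of $D$. Let $E\subseteq\R^2$ and $D\subseteq G(2,1)$ be Borel, with Hausdorff dimensions $d$ and $t>0$. Improving on Kaufman \cite{Kau68}, Ren and Wang \cite{RenWan} proved that
\[
\sup_{V\in D}\dim_H(P_VE)\ge\min\Big\{d,\frac{d+t}{2},1\Big\}.
\]
Falconer \cite{Fal82} proved that some $P_VE$ with $V\in D$ has positive length if $d+t>2$. Both results are sharp, and they cover all Borel sets only when $t=1$. In higher dimensions, restricted projection theorems \cite{PYZ,GGW} show that certain curves in $G(n,m)$ are universal. These again have dimension one.

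Much smaller sets suffice if $E$ is regular. Fiedler and Stull \cite{FieStuProj} found universal sets of arbitrarily small positive dimension for planar sets with equal Hausdorff and packing dimensions, and a universal set of Hausdorff dimension zero for Ahlfors--David regular sets. Orponen \cite{Orp24} and Orponen and Ren \cite{OrpRen24} proved related results on projections of regular sets. For general sets, Greenberg and Turetsky \cite{GreTur} showed that the hyperarithmetic directions can all be exceptional. Fractal families of projections are also studied, through Furstenberg sets, by Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}. We do not use that work, and we have not determined which universal sets it yields.

Our main theorem answers the last two parts of Question \ref{q:main} affirmatively, with no regularity assumption. Let $\cN(D,\delta)$ be the least number of balls of radius $\delta$ which cover $D$.

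\begin{thm}\label{thm:main}
Let $1\le m<n$. There are a compact set $D\subseteq G(n,m)$ with
\begin{equation}\label{eq:size}
\cN(D,\delta)\le\exp\big((\log\log\tfrac1\delta)^{3+o(1)}\big)\qquad(\delta\to0)
\end{equation}
and a Borel probability measure $\sigma$ on $D$ such that the following hold for every analytic set $E\subseteq\R^n$.
\begin{enumerate}
\item[(i)] For $\sigma$-almost every $V$, $\dim_H(P_VE)=\min\{\dim_H(E),m\}$.
\item[(ii)] If $\dim_H(E)>m$, then $\cH^m(P_VE)>0$ for $\sigma$-almost every $V$.
\item[(iii)] If $t>m$ and $\cH^t(E)>0$, then, for $\sigma$-almost every $V$,
\[
\cH^m\big(\{z\in V:\dim_H(E\cap P_V^{-1}\{z\})\ge t-m\}\big)>0.
\]
\end{enumerate}
\end{thm}

By \eqref{eq:size}, the Hausdorff, packing and box dimensions of $D$ are zero. In suitable coordinates, the number of nonzero digits among the first $N$ binary digits of a point of $D$ is at most a power of $\log N$. The next result shows that the double logarithm in \eqref{eq:size} is the correct scale.

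\begin{prop}\label{prop:lower}
Suppose that $D\subseteq G(n,m)$ and $\liminf_{\delta\to0}\cN(D,\delta)/\log\frac1\delta=0$. Then there is a compact set $E\subseteq\R^n$ with $\dim_H(E)=n$ such that $\cH^m(P_VE)=0$ for every $V\in D$.
\end{prop}

Thus Theorem \ref{thm:main} is false if $3$ is replaced by a number less than $1$. We do not know the best exponent.

The proof grows out of the mechanism behind the universal pin sets of \cite{FieStuPinned}. To follow a projection from precision $a$ to precision $b$, one needs the direction only to precision $b-a$. A short random initial segment of the direction can therefore be reused on many short intervals of precisions. On a \textit{yellow} interval, where the information in the point grows quickly, the projection gains as much information as it can. On a \textit{teal} interval, where it grows slowly, the projection determines the point. In \cite{FieStuPinned}, regularity ensures that essentially all the short intervals can be taken to be yellow.

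We apply this dichotomy inside thin tubes. In a tube of aspect ratio $2^{-s}$, the part of the initial segment is played by the digits of the direction just after position $s$. We place short blocks of random digits at sparse, randomly chosen positions $s$. At a given precision $r$, each block tests one short window of precisions, near $r-s$. A single yellow window makes the projection smooth at scale $2^{-r}$. In a teal window, the last $O(\log r)$ digits of the projection must resolve all the branching of the fiber in that window, and they carry enough information to do so only a bounded number of times. Finally, whether the fiber branches in a window is decided before we choose whether to test it. Hence a large fiber cannot avoid the tests, and one of them must find a yellow window.

Since we want positive measure, we measure information by the logarithm of mass, where \cite{FieStuPinned} uses Kolmogorov complexity. Other parts of the argument also have precedents. Applying projection theorems on short ranges of scales is central to \cite{HocShm12,KelShm19}. Submodularity of branching functions of several scales is used in \cite{CPZ}. Discarding a part that is small in $L^1$ and estimating the rest in $L^2$ is familiar from \cite{GIOW}. Our collision estimate is a local form of Kaufman's argument \cite{Kau68}, and reusing a short random seed is a basic device in the theory of extractors \cite{NisZuc96}. The only outside results we need are standard facts from measure theory.

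\subsection{Universal sets for nonlinear projections}

The proof uses only an infinitesimal form of the transversality condition of Peres and Schlag \cite{PerSch00}. Let $\cU\subseteq\R^p\times\R^n$ be open, let $\pi:\cU\to\R^m$ be smooth, and write $\pi_\lambda x=\pi(\lambda,x)$. We call $\pi$ \textit{nondegenerate} if, whenever $e\ne0$ and $D_x\pi(\lambda,x)e=0$, the derivative of $\lambda'\mapsto D_x\pi(\lambda',x)e$ at $\lambda$ has rank $m$. A \textit{$t$-Frostman measure} is a compactly supported Borel probability measure $\mu$ with $\mu(B(x,\rho))\le C\rho^t$ for some $C$ and all $x$ and $\rho$.

\begin{thm}\label{thm:general}
For each $p$ there are a compact set $D_p\subseteq[0,1]^p$ satisfying \eqref{eq:size} and a Borel probability measure $\sigma_p$ on $D_p$ with the following property. Let $\pi:\cU\to\R^m$ be nondegenerate and let $\mu$ be a $t$-Frostman measure on $\R^n$. Then, for $\sigma_p$-almost every $\lambda$ with $\{\lambda\}\times\spt\mu\subseteq\cU$:
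\begin{enumerate}
\item[(i)] if $t\le m$, then $\dim_H(\pi_\lambda(\spt\mu))\ge t$;
\item[(ii)] if $t>m$, then the image measure $\pi_\lambda\mu$ is absolutely continuous, and $\dim_H(\spt\mu\cap\pi_\lambda^{-1}\{z\})\ge t-m$ for $\pi_\lambda\mu$-almost every $z$.
\end{enumerate}
\end{thm}

It is shown in \cite{FieStuPinned} that compact Ahlfors--David regular planar sets of dimension greater than one are universal for pinned distances. Theorem \ref{thm:general} gives a universal pin set of dimension zero in every $\R^n$. With $\|\cdot\|$ the Euclidean norm, put
\[
\Delta_x(E)=\{\|y-x\|:y\in E\},\qquad R_x(E)=\Big\{\frac{y-x}{\|y-x\|}:y\in E\setminus\{x\}\Big\}.
\]

\begin{cor}\label{cor:pins}
Let $n\ge2$ and let $E\subseteq\R^n$ be analytic. For $\sigma_n$-almost every $x\in D_n$,
\[
\dim_H(\Delta_x(E))=\min\{\dim_H(E),1\},\qquad \dim_H(R_x(E))=\min\{\dim_H(E),n-1\}.
\]
Moreover, for $\sigma_n$-almost every $x$, $\cH^1(\Delta_x(E))>0$ if $\dim_H(E)>1$, and $\cH^{n-1}(R_x(E))>0$ if $\dim_H(E)>n-1$.
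\end{cor}

\section{Preliminaries}

Logarithms are to base $2$. We write $|\cdot|$ for the maximum norm and $B(x,\rho)$ for its closed balls. Dyadic cubes are half-open unless stated otherwise. The notation $X\lesssim Y$ means $X=O(Y)$.

We use two standard facts, for which see \cite{BisPer}. By Frostman's lemma, an analytic set $E$ with $\cH^t(E)>0$ contains the support of a $t$-Frostman measure. Let $Q_a(x)$ be the dyadic cube of side $2^{-a}$ containing $x$. By Billingsley's lemma, if a probability measure $\nu$ satisfies $\liminf_a -a^{-1}\log\nu(Q_a(x))\ge t$ for $\nu$-almost every $x$, then every Borel set of positive $\nu$-measure has Hausdorff dimension at least $t$.

\subsection{A sparse random parameter}

For integers $s\ge1$, put
\[
g(s)=\lceil\log(s+4)\log\log(s+4)\rceil,\qquad q_s=\min\{1,g(s)/s\}.
\]
Then $g$ is nondecreasing and $g(s)/\log s\to\infty$. Fix a smooth probability density $\chi$ with compact support in $(0,1)^p$. Take independent random variables $\xi_s$ and $\widetilde U_s$, $s\ge1$, where $\xi_s\in\{0,1\}$ equals $1$ with probability $q_s$, and $\widetilde U_s$ has density $\chi$. Let $U_s$ be obtained by rounding each coordinate of $\widetilde U_s$ down to a multiple of $2^{-g(s)}$. We call $s$ \textit{active} if $\xi_s=1$.

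Given $\lambda_0\in\R^p$ and an integer $s_0\ge1$, define
\begin{equation}\label{eq:Lambda}
\Lambda=\lambda_0+\sum_{j\ge s_0}\xi_j2^{-j}U_j,\qquad
\Lambda_s=\lambda_0+\sum_{s_0\le j<s}\xi_j2^{-j}U_j.
\end{equation}
These points lie in the cube $\cB=\lambda_0+[0,2^{1-s_0}]^p$, and $|\Lambda-\Lambda_s|\le2^{1-s}$. An object is \textit{determined before $s$} if it depends only on the pairs $(\xi_j,U_j)$ with $j<s$.

\begin{lem}\label{lem:size}
Let $\lambda_0=0$ and $s_0=1$. There is a compact set $D_p\subseteq[0,1]^p$ satisfying \eqref{eq:size} such that $\PP(\Lambda\in D_p)\ge\frac12$.
\end{lem}

\begin{proof}
Let $S_N=\sum_{s\le N}\xi_s$ and $L_N=g(N)\log(2N)$. We have $\E S_N\le L_N$, so $\E 2^{S_N}\le\exp(L_N)\le2^{2L_N}$. Hence $\PP(S_N>4L_N)\le2^{-2L_N}\le(2N)^{-2}$. With probability at least $\frac12$, then, $S_N\le4L_N$ for every $N$.

Let $D_p$ be the set of sums $\sum_s\xi_s2^{-s}U_s$ in which $(\xi_s)$ satisfies all these inequalities and $U_s\in2^{-g(s)}\Z^p\cap[0,1)^p$. It is a continuous image of a closed subset of a product of finite sets, so it is compact. The sum over $s\le N$ takes at most $(1+N2^{pg(N)})^{4L_N}$ values, and the remaining terms add at most $2^{-N}$. Thus, for large $N$,
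\[
\log\cN(D_p,2^{-N})\lesssim(\log N)^3(\log\log N)^2.\qedhere
\]
\end{proof}

We define $\sigma_p$ to be the law of this $\Lambda$ conditioned on $\Lambda\in D_p$.

\subsection{Transversality}

From here to the end of Section \ref{sec:projection}, we fix a nondegenerate family $\pi$, a choice of $\lambda_0$ and $s_0$, and a compact set $\Omega\subseteq\R^n$ of diameter at most $1$ such that $\cB\times\Omega\subseteq\cU$.

\begin{lem}\label{lem:transversal}
There are constants $0<c_0<1<C_0$ with the following property. Let $x,y\in\Omega$ with $0<|x-y|\le c_0$, and put
\[
h(\lambda)=\frac{\pi_\lambda x-\pi_\lambda y}{|x-y|}.
\]
Then the first and second derivatives of $h$ have norm at most $C_0$ on $\cB$. If $\lambda\in\cB$ and $|h(\lambda)|\le c_0$, then $Dh(\lambda)$ has $m$ singular values of size at least $c_0$.
\end{lem}

\begin{proof}
For an $m\times p$ matrix $A$, let $\tau(A)=\min_{\|w\|=1}\|A^Tw\|$. For $x\in\Omega$ and $|e|=1$, let $h_0(\lambda)=D_x\pi(\lambda,x)e$. By nondegeneracy and compactness, $|h_0|+\tau(Dh_0)$ has a positive lower bound on $\cB$ which is independent of $x$ and $e$.

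Take $e=(x-y)/|x-y|$. When $|x-y|$ is small,
\[
h(\lambda)=\int_0^1D_x\pi(\lambda,y+\theta(x-y))e\,d\theta,
\]
so $h$ is within $O(|x-y|)$ of $h_0$ in $C^2(\cB)$. Both claims follow, since $\tau$ is Lipschitz.
\end{proof}

In particular, for $x,y\in\Omega$ with $|x-y|\le c_0$,
\begin{equation}\label{eq:truncate}
\big|(\pi_\Lambda x-\pi_\Lambda y)-(\pi_{\Lambda_s}x-\pi_{\Lambda_s}y)\big|\le2C_02^{-s}|x-y|.
\end{equation}

\subsection{Information in tubes}

Let $\mu$ be a Borel probability measure on $\Omega$. For $\lambda\in\cB$, $x\in\spt\mu$ and integers $a,b\ge0$, define
\begin{align*}
T_\lambda(x;a,b)&=\{y\in\Omega:|x-y|\le2^{-a},\ |\pi_\lambda x-\pi_\lambda y|\le2^{-b}\},\\
I_\lambda(x;a,b)&=-\log\mu(T_\lambda(x;a,b)).
\end{align*}
We omit $x$ when it is clear. The number $I_\lambda(a,b)$ is the information in $a$ digits of $x$ together with $b$ digits of $\pi_\lambda x$. It is finite, and nondecreasing in $a$ and in $b$.

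We call $x$ \textit{$r$-typical for $\lambda$} if, for all integers $0\le a\le a'\le r$ and $0\le b\le b'\le r$,
\begin{align}
I_\lambda(a',b')-I_\lambda(a,b)&\le n(a'-a)+m(b'-b)+7\log r,\tag{T1}\label{T1}\\
I_\lambda(a',b')-I_\lambda(a',b)&\le I_\lambda(a,b')-I_\lambda(a,b)+21\log r.\tag{T2}\label{T2}
\end{align}
The second inequality says that knowing more of $x$ does not make new digits of the projection more informative.

\begin{lem}\label{lem:typical}
For every $\lambda\in\cB$ and $r\ge2$, the points which are not $r$-typical for $\lambda$ have $\mu$-measure $O(r^{-3})$. The constant depends only on $n$ and $m$.
\end{lem}

\begin{proof}
An \textit{$(a,b)$-cell} for $\lambda$ is a set $\Omega\cap Q\cap\pi_\lambda^{-1}(Q')$, where $Q$ and $Q'$ are dyadic cubes of sides $2^{-a}$ and $2^{-b}$. Let $I^*(a,b)=-\log\mu(P)$, where $P$ is the $(a,b)$-cell containing $x$. Let $P^+$ be the union of the $3^{n+m}$ cells whose two cubes equal or are adjacent to those of $P$. Then $P\subseteq T_\lambda(x;a,b)\subseteq P^+$. In particular, $I_\lambda\le I^*$.

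Each $(a,b)$-cell is the union of at most $L=2^{n(a'-a)+m(b'-b)}$ cells of type $(a',b')$. Hence
\[
\int2^{I^*(a',b')-I_\lambda(a,b)}\,d\mu\le L\sum_P\mu(P^+)\le3^{n+m}L.
\]
Each $(a',b')$-cell is the intersection of an $(a,b')$-cell $P'$ and an $(a',b)$-cell $P''$ lying in one $(a,b)$-cell $P$. Summing over cells of positive measure gives
\[
\int2^{I^*(a',b')+I^*(a,b)-I^*(a,b')-I^*(a',b)}\,d\mu
\le\sum_P\sum_{P',P''\subseteq P}\frac{\mu(P')\mu(P'')}{\mu(P)}=1.
\]
Apply Markov's inequality for each of the $O(r^4)$ choices of indices. Outside a set of measure $O(r^{-3})$, the first integrand is always at most $r^7L$ and the second is always at most $r^7$. The first bound gives \eqref{T1}. With $a'=a$ and $b'=b$, it also gives $I^*\le I_\lambda+7\log r$. The second bound then gives \eqref{T2}.
\end{proof}

\section{Projection theorem}\label{sec:projection}

Fix a smooth probability density $\varphi$ on $\R^m$ which is supported in $[-2,2]^m$ and positive on $[-1,1]^m$. Put $\varphi_r(z)=2^{mr}\varphi(2^rz)$ and $\psi_r=\varphi_r-\varphi_{r-1}$. Then $\psi_r(z)=2^{mr}\psi_0(2^rz)$, where $\psi_0$ has integral zero and is supported in $[-4,4]^m$. Our positive results all come from the following estimate at a single precision.

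\begin{thm}\label{thm:projection}
For every $\ve\in(0,1)$ there is a constant $C$ such that the following holds. Let $\mu$ be a Borel probability measure on $\Omega$, let $r\ge1$ be an integer, and put $\Theta_r=\sup_x\mu(B(x,2^{-r}))$. Then
\[
\E\int_{\R^m}\Big(|(\pi_\Lambda\mu)*\psi_r(z)|-2^{(m+\ve)r}\Theta_r\Big)_+\,dz\le Cr^{-3}.
\]
\end{thm}

In Section \ref{ssec:lemmas} we describe what one block of random digits does to a yellow or a teal window. In Section \ref{ssec:finding} we show that a point with a large fiber is very likely to have an active yellow window. Section \ref{ssec:mainproj} combines these facts.

Throughout, constants may depend on $\pi,\cB,\Omega,\chi,\varphi$ and $\ve$, but never on $\mu$ or $r$. The integral in the theorem is at most $2$, so we may assume that $r$ exceeds any such constant. Fix an integer $\kappa$ with $2^\kappa\ge8+2C_0$, and set
\begin{gather*}
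\eta=\frac{\ve}{10n},\qquad C_1=23+10(n+m),\\
J=\lceil10\log r\rceil,\qquad W=\Big\lceil\frac{32(C_1+37)}{\ve}\log r\Big\rceil.
\end{gather*}
Note that $J\le W\lesssim\log r$. Let $\cS$ be the set of integers in $[\eta r,(1-\eta)r]$. For $s\in\cS$ we always write $v=r-s$, and we call the integer interval $[v-W,v]$ the \textit{window} of $s$. Since $r$ is large, $s\ge s_0$ and $2^{-(v-W)}\le c_0$.

\subsection{Projection lemmas}\label{ssec:lemmas}

For $s\in\cS$, $x\in\spt\mu$ and $a$ in the window of $s$, define the tube density
\[
F_s(x,a)=2^{m(a+s)}\mu\big(T_{\Lambda_s}(x;a,a+s-\kappa)\big).
\]
It is determined before $s$. We write $\E_s$ for expectation over $\widetilde U_s$, with all the other random variables fixed.

\begin{lem}\label{lem:collision}
Let $H:\R^m\to\R$ be Lipschitz and supported in $[-8,8]^m$. Suppose that $s\in\cS$ is active, $x\in\spt\mu$ and $u\in[v-W,v]$. Then
\[
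2^{mr}\int_{B(x,2^{-u})}\big|\E_sH\big(2^r(\pi_\Lambda x-\pi_\Lambda y)\big)\big|\,d\mu(y)
\lesssim\sum_{a=u}^{v}\Big(\Big|\int H\Big|+2^{a-v}\Big)F_s(x,a),
\]
where the constant may also depend on $H$.
\end{lem}

\begin{proof}
Split $B(x,2^{-u})$ into the ball $Y_v=B(x,2^{-v})$ and the annuli
\[
Y_a=\{y:2^{-a-1}<|x-y|\le2^{-a}\},\qquad u\le a<v.
\]
If the integrand is nonzero at $y\in Y_a$, then \eqref{eq:truncate} gives
\[
|\pi_{\Lambda_s}x-\pi_{\Lambda_s}y|\le8\cdot2^{-r}+2C_02^{-a-s}\le2^{\kappa-a-s}.
\]
Such points $y$ have total measure at most $2^{-m(a+s)}F_s(x,a)$. As $H$ is bounded, this handles $Y_v$. For $y\in Y_a$ with $a<v$, put $R=2^v|x-y|$. Then $R$ is comparable to $2^{v-a}$, and $1\le R\le2^W$. It suffices to prove that
\begin{equation}\label{eq:pair}
\big|\E_sH\big(2^r(\pi_\Lambda x-\pi_\Lambda y)\big)\big|\lesssim R^{-m}\Big(\Big|\int H\Big|+R^{-1}\Big).
\end{equation}

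Write $\Lambda=\lambda'+2^{-s}U_s$, where $\lambda'\in\cB$ does not depend on $\widetilde U_s$. With $h$ as in Lemma \ref{lem:transversal}, let $w_0=2^sR\,h(\lambda')$ and $A=Dh(\lambda')$. By Taylor's theorem,
\[
2^r(\pi_\Lambda x-\pi_\Lambda y)=2^sR\,h(\Lambda)=w_0+RA\widetilde U_s+O\big(R(2^{-s}+2^{-g(s)})\big).
\]
The error is $O(R^{-m-1})$, because $R$ is at most a fixed power of $r$, while $s\ge\eta r$ and $g(s)/\log s\to\infty$. Since $H$ is Lipschitz, we need only estimate $\E_sH(w_0+RA\widetilde U_s)$.

If $|h(\lambda')|>c_0$, then $|w_0+RA\widetilde U_s|\ge R(c_02^s-C_0)>8$, and this expectation vanishes. Otherwise $A$ has $m$ singular values comparable to $1$. It is therefore an orthogonal projection of rank $m$ followed by an isomorphism of bounded distortion. As $\chi$ is smooth and compactly supported, $A\widetilde U_s$ has a density $\rho$ with supremum and Lipschitz constant $O(1)$. Hence
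\begin{align*}
\E_sH(w_0+RA\widetilde U_s)&=R^{-m}\int H(w)\rho\Big(\frac{w-w_0}{R}\Big)\,dw\\
&=R^{-m}\Big(\rho(-w_0/R)\int H+O(R^{-1})\Big),
\end{align*}
which proves \eqref{eq:pair}.
\end{proof}

Let $F_s^*(x)=\max_{v-W\le a\le v}F_s(x,a)$. We call $s$ \textbf{yellow} for $x$ if
\[
F_s^*(x)\ge r^{10}\max_{v-J\le a\le v}F_s(x,a),
\]
and \textbf{teal} for $x$ otherwise. The color is determined before $s$. The names are borrowed from \cite{FieStuPinned}. In the yellow case, the information in these tubes grows at average rate at least $m$ from the maximizing precision onward, with a logarithmic surplus at the end.

The first case gives cancellation at scale $2^{-r}$.

\begin{lem}\label{lem:yellow}
Let $s\in\cS$ be active. Let $G\subseteq\spt\mu$ be a Borel set, determined before $s$, such that $s$ is yellow for every $x\in G$. Then
\[
\E_s\big\|\pi_\Lambda(\mu|_G)*\psi_r\big\|_{L^1}\lesssim Wr^{-5}.
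\]
\end{lem}

\begin{proof}
Let $G^u$ be the set of $x\in G$ for which $u$ is the least precision in the window with $F_s(x,u)=F_s^*(x)$. For $x\in G^u$, treating $a<v-J$ and $a\ge v-J$ separately gives
\begin{equation}\label{eq:surplus}
\sum_{a=u}^v2^{a-v}F_s(x,a)\le(2^{-J}+2r^{-10})F_s(x,u)\le3r^{-10}F_s(x,u).
\end{equation}

Let $P$ be a $(u,u+s)$-cell for $\Lambda_s$, as in the proof of Lemma \ref{lem:typical}, and let $\nu=\mu|_{G^u\cap P}$. This measure does not depend on $\widetilde U_s$. Let $P^\sharp$ be the union of the $(u,u+s)$-cells whose two cubes are within $2^{-u}$ and $2^{\kappa-u-s}$, respectively, of those of $P$. The sets $P^\sharp$ have bounded overlap, and $F_s(x,u)\le2^{m(u+s)}\mu(P^\sharp)$ for $x\in P$.

Put $H(w)=\int\psi_0(z)\psi_0(z+w)\,dz$. This function has integral zero. By Lemma \ref{lem:collision} and \eqref{eq:surplus},
\begin{align*}
\E_s\|\pi_\Lambda\nu*\psi_r\|_{L^2}^2
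&=2^{mr}\iint\E_sH\big(2^r(\pi_\Lambda x-\pi_\Lambda y)\big)\,d\nu(y)\,d\nu(x)\\
&\lesssim r^{-10}2^{m(u+s)}\mu(P^\sharp)^2.
\end{align*}
By \eqref{eq:truncate}, $\pi_\Lambda(P)$ has diameter $O(2^{-u-s})$. Since $u+s\le r$, the support of $\pi_\Lambda\nu*\psi_r$ has measure $O(2^{-m(u+s)})$. The Cauchy--Schwarz inequality now gives
\[
\E_s\|\pi_\Lambda\nu*\psi_r\|_{L^1}\lesssim r^{-5}\mu(P^\sharp).
\]
Sum over $P$ and over the $W+1$ values of $u$.
\end{proof}

In the teal case, the projection at precision $r$ nearly determines the digits of $x$ in the window, given the earlier digits. From now on we write $I=I_\Lambda$.

\begin{lem}\label{lem:teal}
Fix $x\in\spt\mu$. Outside an event of probability $O(r^{-3})$, the following holds. If $x$ is $r$-typical for $\Lambda$, then every $s\in\cS$ which is active and teal for $x$ satisfies
\[
I(v,r)-I(v-W,r)\le C_1\log r.
\]
\end{lem}

\begin{proof}
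Apply Lemma \ref{lem:collision} with $u=v-W$ and with a nonnegative $H$ equal to $1$ on $[-1,1]^m$. For active $s$, it gives
\[
2^{mr}\,\E_s\,\mu(T_\Lambda(v-W,r))\lesssim WF_s^*(x).
\]
By Markov's inequality and a union bound, outside an event of probability $O(Wr^{-4})$, every active $s\in\cS$ satisfies
\[
2^{mr}\mu(T_\Lambda(v-W,r))\le r^5F_s^*(x).
\]
If $s$ is also teal, we obtain
\begin{align*}
\mu(T_\Lambda(v-W,r))&\le r^{15}\max_{v-J\le a\le v}\mu\big(T_{\Lambda_s}(a,a+s-\kappa)\big)\\
&\le r^{15}\mu\big(T_\Lambda(v-J,r-J-\kappa-1)\big),
\end{align*}
where the second inequality follows from \eqref{eq:truncate}. By \eqref{T1},
\[
I(v,r)-I(v-W,r)\le22\log r+(n+m)J+m(\kappa+1)\le C_1\log r.\qedhere
\]
\end{proof}

\subsection{Finding a yellow window}\label{ssec:finding}

We call $x$ \textit{heavy} if
\[
I(x;r,r)-I(x;0,r)\ge\ve r/2.
\]
This says that the fiber through $x$ is large at precision $r$. We examine the fiber at the slightly lower precision $r'=r-2W$. Call $s\in\cS$ \textit{branching} for $x$ if
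\[
I_{\Lambda_s}(v,r')-I_{\Lambda_s}(v-W,r')\ge\ve W/16.
\]
Since this definition uses $\Lambda_s$, branching is determined before $s$.

Little is lost by using $\Lambda_s$ here. For $a\in[v-W,v]$ we have $2C_02^{-s-a}\le2C_02^{W-r}\le2^{-r'-1}$. So \eqref{eq:truncate} gives
\[
T_\Lambda(a,r'+1)\subseteq T_{\Lambda_s}(a,r')\subseteq T_\Lambda(a,r'-1).
\]
If $x$ is $r$-typical for $\Lambda$, it follows from \eqref{T1} that
\begin{equation}\label{eq:compare}
|I_{\Lambda_s}(a,r')-I(a,r')|\le8\log r,\qquad a\in[v-W,v].
\end{equation}

\begin{lem}\label{lem:many}
If $x$ is heavy and $r$-typical for $\Lambda$, then at least $\ve r/(16n)$ elements of $\cS$ are branching for $x$.
\end{lem}

\begin{proof}
Write $f(a)=I(a,r')$. By heaviness, monotonicity and \eqref{T1}, we have $f(r)-f(0)\ge\ve r/2-O(W)$. As $s$ runs over $\cS$, so does $v$. Let $v_-$ and $v_+$ be the least and greatest elements of $\cS$. Telescoping, and then applying \eqref{T1} at both ends, gives
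\begin{align*}
\sum_{v\in\cS}\big(f(v)-f(v-W)\big)&\ge W\big(f(v_+-W)-f(v_-)\big)\\
&\ge W\big(\ve r/2-2n\eta r-O(W)\big)\ge\ve rW/4.
\end{align*}
Each term is at most $2nW$ by \eqref{T1}, and the terms smaller than $\ve W/8$ contribute at most $\ve rW/8$. So at least $\ve r/(16n)$ terms are at least $\ve W/8$. The corresponding $s$ are branching by \eqref{eq:compare}, since $16\log r\le\ve W/16$.
\end{proof}

The digits of the projection between $r'$ and $r$ can resolve only a few of these windows.

\begin{lem}\label{lem:few}
Fix $x\in\spt\mu$. Outside an event of probability $O(r^{-3})$, if $x$ is $r$-typical for $\Lambda$, then at most $384m/\ve$ elements of $\cS$ are simultaneously active, teal and branching for $x$.
\end{lem}

\begin{proof}
Discard the exceptional event of Lemma \ref{lem:teal}. Also discard the event that some $W$ consecutive elements of $\cS$ include five active ones. Its probability is at most $r(Wg(r)/(\eta r))^5\lesssim r^{-3}$.

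Suppose that $x$ is $r$-typical and that $\ell\ge1$ elements are active, teal and branching. Taking every fourth one, we find $k\ge\ell/4$ of them whose windows $[v_i-W,v_i]$ satisfy $v_i\le v_{i+1}-W$. Define
\[
K(a)=I(a,r)-I(a,r').
\]
By \eqref{T1}, $0\le K(a)\le3mW$ for $0\le a\le r$. Across each chosen window, \eqref{eq:compare} and Lemma \ref{lem:teal} give
\begin{align*}
K(v_i-W)-K(v_i)&=\big(I(v_i,r')-I(v_i-W,r')\big)-\big(I(v_i,r)-I(v_i-W,r)\big)\\
&\ge\ve W/16-(16+C_1)\log r.
\end{align*}
Between the windows, \eqref{T2} gives $K(v_i)-K(v_{i+1}-W)\ge-21\log r$. Adding these inequalities and recalling the choice of $W$, we get
\[
3mW\ge K(v_1-W)-K(v_k)\ge k\big(\ve W/16-(C_1+37)\log r\big)\ge k\ve W/32.
\]
Thus $\ell\le4k\le384m/\ve$.
\end{proof}

We now use the randomness of the active positions.

\begin{prop}\label{prop:yellowexists}
Let $X$ be the random set of heavy points $x$ for which no $s\in\cS$ is both active and yellow. Then $\E\,\mu(X)\lesssim r^{-3}$.
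\end{prop}

\begin{proof}
Fix $x\in\spt\mu$, and let $\beta_s$ be the indicator that $s$ is branching for $x$. Consider the event
\begin{equation}\label{eq:unlucky}
\sum_{s\in\cS}\beta_s\ge\frac{\ve r}{16n}\qquad\text{and}\qquad\sum_{s\in\cS}\beta_s\xi_s\le\frac{384m}{\ve}.
\end{equation}
Since $\beta_s$ is determined before $s$, successive conditioning shows that
\[
Z=\prod_{s\in\cS}2^{-\beta_s\xi_s}(1-q_s/2)^{-\beta_s}
\]
has expectation $1$. For $s\in\cS$ we have $q_s\ge g(\lceil\eta r\rceil)/r$. Hence, on the event \eqref{eq:unlucky},
\[
Z\ge2^{-384m/\ve}\exp\Big(\frac{\ve\,g(\lceil\eta r\rceil)}{32n}\Big)\ge r^3
\]
for large $r$. So \eqref{eq:unlucky} has probability at most $r^{-3}$.

Suppose that $x\in X$ and that $x$ is $r$-typical for $\Lambda$. Then every active $s\in\cS$ is teal. By Lemmas \ref{lem:many} and \ref{lem:few}, either \eqref{eq:unlucky} holds or the exceptional event of Lemma \ref{lem:few} occurs. This has probability $O(r^{-3})$, uniformly in $x$. Integrate in $x$, and apply Lemma \ref{lem:typical} for each value of $\Lambda$ to handle the points which are not typical.
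\end{proof}

\subsection{Main projection theorem}\label{ssec:mainproj}

\begin{proof}[Proof of Theorem \ref{thm:projection}]
For $s\in\cS$, let $G_s$ be the set of $x\in\spt\mu$ such that $s$ is yellow for $x$, and no smaller element of $\cS$ is both active and yellow for $x$. This set is determined before $s$. The support of $\mu$ is the disjoint union of the sets $G_s$ with $s$ active, the set $X$ of Proposition \ref{prop:yellowexists}, and a set $Y$ containing no heavy points.

Let $\mu'=\mu-\mu|_Y$. By Lemma \ref{lem:yellow}, Proposition \ref{prop:yellowexists} and the bound $\|\psi_r\|_{L^1}\le2$,
\[
\E\|\pi_\Lambda\mu'*\psi_r\|_{L^1}\lesssim r\cdot Wr^{-5}+r^{-3}\lesssim r^{-3}.
\]

Now let $Q\subseteq\R^m$ be a dyadic cube of side $2^{-r}$ which contains $\pi_\Lambda x$ for some $x\in Y$. Since $\Omega$ has diameter at most $1$ and $x$ is not heavy,
\[
\pi_\Lambda\mu(Q)\le\mu(T_\Lambda(x;0,r))\le2^{\ve r/2}\mu(T_\Lambda(x;r,r))\le2^{\ve r/2}\Theta_r.
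\]
It follows that $|\pi_\Lambda(\mu|_Y)*\psi_r|\lesssim2^{(m+\ve/2)r}\Theta_r$ everywhere. For large $r$, the integrand in the theorem is therefore at most $|\pi_\Lambda\mu'*\psi_r|$, which completes the proof.
\end{proof}

\section{Reduction to the classical statements}

We first sum Theorem \ref{thm:projection} over all precisions.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Take $D_p$ and $\sigma_p$ from Lemma \ref{lem:size}, and put $\Omega=\spt\mu$. After dilating the variable $x$, we may assume that $\Omega$ has diameter at most $1$.

Let $\Lambda$ be as in Lemma \ref{lem:size}. If $\{\Lambda\}\times\Omega\subseteq\cU$, then $(\Lambda_{s_0}+[0,2^{1-s_0}]^p)\times\Omega\subseteq\cU$ for some $s_0$. There are countably many possible pairs $(s_0,\Lambda_{s_0})$. Conditioned on $\Lambda_{s_0}=\lambda_0$, the parameter has the form \eqref{eq:Lambda}. It therefore suffices to prove that the conclusions hold almost surely in the setting of Section \ref{sec:projection}.

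Choose $C_2$ with $\mu(B(x,\rho))\le C_2\rho^t$, and fix a small rational $\ve>0$. For a Borel set $A\subseteq\R^n$, define
\[
e_r^A=\Big(|\pi_\Lambda(\mu|_A)*\psi_r|-C_22^{(m-t+\ve)r}\Big)_+,\qquad M_a^A=\sum_{r>a}e_r^A.
\]
Applying Theorem \ref{thm:projection} to the normalization of $\mu|_A$ gives
\begin{equation}\label{eq:tail}
\E\|M_a^A\|_{L^1}\lesssim a^{-2}\mu(A),\qquad a\ge1,
\end{equation}
uniformly in $A$.

\medskip
\noindent\textbf{Case $t\le m$.} Let $N$ be large and put $a=\lfloor\ve N/m\rfloor$. We have $\pi_\Lambda\mu*\varphi_a\lesssim2^{\ve N}$ and $\varphi_N=\varphi_a+\sum_{a<r\le N}\psi_r$. Hence
\[
\pi_\Lambda\mu*\varphi_N\le O(2^{(m-t+\ve)N})+M_a^\Omega.
\]
Let $Z_N$ be the union of the dyadic cubes $Q\subseteq\R^m$ of side $2^{-N}$ with $\pi_\Lambda\mu(Q)\ge2^{-(t-2\ve)N}$. On such a cube,
\[
\pi_\Lambda\mu*\varphi_N\gtrsim2^{mN}\pi_\Lambda\mu(Q)\ge2^{(m-t+2\ve)N}.
\]
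For large $N$, these inequalities force $\pi_\Lambda\mu(Q)\lesssim\int_QM_a^\Omega$. By \eqref{eq:tail}, $\E\,\pi_\Lambda\mu(Z_N)\lesssim N^{-2}$. Almost surely, then, $\pi_\Lambda\mu$-almost every point lies in only finitely many $Z_N$. Billingsley's lemma gives $\dim_H(\pi_\Lambda\Omega)\ge t-2\ve$, and we let $\ve\to0$.

\medskip
\noindent\textbf{Case $t>m$.} Take $\ve<t-m$ and put $\gamma=t-m-\ve$. The functions $\pi_\Lambda\mu*\psi_r$ are supported in a fixed bounded set. By \eqref{eq:tail}, the sum of their $L^1$ norms is almost surely finite. Thus $\pi_\Lambda\mu*\varphi_N$ converges in $L^1$. It also converges weakly to $\pi_\Lambda\mu$, so this measure has a density $f$.

For a dyadic cube $Q\subseteq\R^n$ of side $2^{-a}$, $a\ge1$, let $f_Q$ be the density of $\pi_\Lambda(\mu|_Q)$. Then $f_Q=f_Q*\varphi_a+\sum_{r>a}f_Q*\psi_r$ in $L^1$, and $f_Q*\varphi_a\lesssim2^{(m-t)a}$. Hence, for a constant $C_3$,
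\[
f_Q\le C_32^{-\gamma a}+M_a^Q\qquad\text{almost everywhere.}
\]
It follows that
\[
\mu\big(\{x\in Q:f_Q(\pi_\Lambda x)>2C_32^{-\gamma a}\}\big)=\int_{\{f_Q>2C_32^{-\gamma a}\}}f_Q\le2\|M_a^Q\|_{L^1}.
\]
By \eqref{eq:tail}, the sum of these quantities over all $a$ and $Q$ has finite expectation. Almost surely, therefore, $\mu$-almost every $x$ satisfies $f_{Q_a(x)}(\pi_\Lambda x)\le2C_32^{-\gamma a}$ for all large $a$.

Disintegrate $\mu=\int\mu_z\,d\pi_\Lambda\mu(z)$. For $\pi_\Lambda\mu$-almost every $z$, the probability measure $\mu_z$ is carried by $\Omega\cap\pi_\Lambda^{-1}\{z\}$, we have $f(z)>0$, and $\mu_z(Q)=f_Q(z)/f(z)$ for every dyadic $Q$. By Billingsley's lemma, $\pi_\Lambda\mu$-almost every fiber has Hausdorff dimension at least $\gamma$. Again we let $\ve\to0$.
\end{proof}

It remains to check nondegeneracy in our three examples. In each of them the upper bound on the dimension of the image is immediate, because the maps are locally Lipschitz. We may also assume that $\dim_H(E)>0$.

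\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p=m(n-m)$, and identify $\R^p$ with the $m\times(n-m)$ matrices. For $x=(x',x'')\in\R^m\times\R^{n-m}$, put $\pi_\lambda x=x'+\lambda x''$. If $e\ne0$ and $e'+\lambda e''=0$, then $e''\ne0$, so the linear map $\lambda\mapsto\lambda e''$ is onto. Thus $\pi$ is nondegenerate on $\R^p\times\R^n$.

Let $V_\lambda=(\ker\pi_\lambda)^\perp$, and let $D$ and $\sigma$ be the images of $D_p$ and $\sigma_p$ under $\lambda\mapsto V_\lambda$. This map is Lipschitz on $[0,1]^p$, so \eqref{eq:size} holds. Moreover, $\pi_\lambda$ is $P_{V_\lambda}$ followed by a linear isomorphism from $V_\lambda$ onto $\R^m$.

Part (iii) now follows from Frostman's lemma and Theorem \ref{thm:general}(ii). It implies (ii), and hence also (i) when $\dim_H(E)>m$. If $\dim_H(E)\le m$, apply Theorem \ref{thm:general}(i) to $t$-Frostman measures supported in $E$, for a sequence of exponents $t$ increasing to $\dim_H(E)$.
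\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pins}]
For distances, take $\pi_\lambda x=\|x-\lambda\|$ on $\{x\ne\lambda\}$. Then $D_x\pi\,e=e\cdot(x-\lambda)/\|x-\lambda\|$. Where this vanishes, its gradient in $\lambda$ is $-e/\|x-\lambda\|\ne0$.

For radial projections, fix a coordinate $i$, and let a bar denote deletion of that coordinate. Take $\pi_\lambda x=(\bar x-\bar\lambda)/(x_i-\lambda_i)$ on $\{x_i\ne\lambda_i\}$. On either side of $\{x_i=\lambda_i\}$, this is the radial projection from $\lambda$ followed by a smooth chart on a hemisphere. We have
\[
D_x\pi\,e=\frac{\bar e-e_i\pi_\lambda x}{x_i-\lambda_i}.
\]
If this vanishes and $e\ne0$, then $e_i\ne0$. Its derivative in $\bar\lambda$ is $e_i(x_i-\lambda_i)^{-2}$ times the identity. So all these families are nondegenerate.

Let $0<t<\dim_H(E)$, and let $\mu$ be a $t$-Frostman measure supported in $E$. Apply Theorem \ref{thm:general} to each family and to the normalized restriction of $\mu$ to each closed dyadic cube of positive measure. This discards only a $\sigma_n$-null set. Since $\mu$ has no atoms, every $\lambda$ lies outside one of these cubes, and that cube lies in $\{x_i>\lambda_i\}$ or $\{x_i<\lambda_i\}$ for some $i$. The corollary follows on letting $t$ increase to $\dim_H(E)$ along a sequence.
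\end{proof}

\section{A lower bound for the number of directions}

We finish by showing that, if there are too few directions, a set of full dimension can be made to line up with each of them in turn.

\begin{proof}[Proof of Proposition \ref{prop:lower}]
We use the metric $\|P_V-P_{V'}\|$ on $G(n,m)$. Set $N_1=1$. For $j\ge2$, choose an integer $N_j\ge j^2N_{j-1}$ such that $k_j=\cN(D,2^{-N_j})\le N_j/j^2$. Take a cover of $D$ by $k_j$ balls of radius $2^{-N_j}$, and choose a unit vector $e_{j,i}$ in the subspace at the center of the $i$th ball.

We construct $E\subseteq[0,1]^n$ from closed dyadic cubes. At each generation we keep all children of the surviving cubes, except in the following disjoint stretches. For $j\ge2$ and $1\le i\le k_j$, consider a surviving cube of generation $N_j-ij$, and let $\ell_{j,i}$ be its side length. Its width in every direction is at least $\ell_{j,i}$, so it meets the set
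\[
\{x:x\cdot e_{j,i}\in\ell_{j,i}\Z\}.
\]
For the next $j$ generations we keep only one descendant of this cube, chosen to meet that set. Let $E$ be the resulting compact set.

The stretches belonging to $j$ contain at most $N_j/j$ generations, all in $(N_j/2,N_j]$. So only $o(N)$ of the first $N$ generations lie in stretches. The natural measure on $E$ gives each ball of radius $2^{-N}$ mass at most $2^{-nN+o(N)}$, and hence $\dim_H(E)=n$.

Now let $V\in D$ and $j\ge2$. For some $i$, the vector $e=P_Ve_{j,i}$ satisfies
\[
\|e-e_{j,i}\|\le2^{-N_j}\le2^{-j}\ell_{j,i}.
\]
In particular, $\frac12\le\|e\|\le1$. For every $x\in E$, the number $P_Vx\cdot e=x\cdot e$ is within $O(2^{-j}\ell_{j,i})$ of $\ell_{j,i}\Z$. Since $P_VE$ is bounded, $\cH^m(P_VE)\lesssim2^{-j}$. As $j$ is arbitrary, $\cH^m(P_VE)=0$.
\end{proof}

\end{document}
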